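# The Hanna Neumann inequality and the rank of the join, in free and locally quasiconvex groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all possible ranks of the intersection and the join of two subgroups of given ranks in a free group. This proves a conjecture of Soroko and answers a question of Ivanov. The underlying inequality sharpens the Friedman–Mineyev theorem. We prove that it holds in all limit groups and in all torsion-free, cubulated, locally quasiconvex hyperbolic groups. In particular, the latter groups, which include all one-relator groups with negative immersions, satisfy the strengthened Hanna Neumann inequality.

## 1. Introduction

Write $b(H)$ for the first $L^2$-Betti number of a finitely generated group $H$. If $H$ is free, then $b(H)=\max(\operatorname{rk}H-1,0)$. For all finitely generated subgroups in Theorems A–C, $b(H)$ equals the reduced Euler characteristic $\max(-\chi(H),0)$.

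### Previous results

Friedman [Fr] and Mineyev [Mi] proved that finitely generated subgroups $H,K$ of a free group $G$ satisfy the strengthened Hanna Neumann inequality

$$\sum_{HsK\in H\backslash G/K} b(H\cap sKs^{-1})\le b(H)\,b(K).\tag{1}$$

We address two problems left open by this theorem.

*How does the bound depend on the join?* Let $H\cap K\neq1$, and put $h=b(H)$, $k=b(K)$, $r=b(\langle H,K\rangle)$ and $i=h+k+1-r$. Kent [Ke] proved that $b(H\cap K)\le 2hk-r\min(h,k)$. Dicks and Ivanov proved that $b(H\cap K)\le i(i-1)/2$; see [I2]. Soroko [So] showed that the last inequality is strict for $i\ge3$, conjectured the exact set of realizable ranks, and proved the conjecture when $\operatorname{rk}H=2$. The conjecture contains Ivanov's question [I1] of whether $b(H\cap K)=hk>0$ forces $r=1$.

*Which other groups satisfy (1)?* It is known for surface groups (Antolín–Jaikin-Zapirain [AJ]) and for limit groups (Brown–Kharlampovich [BK], Fisher–Morales [FM]). It is also known for graphs of free groups with cyclic edge groups that are hyperbolic relative to virtually abelian subgroups [FM]. For intersections of locally quasiconvex subgroups, Lazarovich and Munro [LM] give a rank bound that depends on the ambient group.

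### New results

**Theorem A** (Soroko's conjecture)**.** *Let $F$ be a non-abelian free group and let $1\le h\le k$. There are subgroups $H,K\le F$ with*
$$\operatorname{rk}H=h+1,\quad \operatorname{rk}K=k+1,\quad \operatorname{rk}\langle H,K\rangle=h+k+2-i,\quad \operatorname{rk}(H\cap K)=c$$
*if and only if $0\le i\le h+k$ and*
$$0\le c\le\begin{cases}0,& i=0,\\ \lfloor i^2/4\rfloor+1,&1\le i\le 2h,\\ h(i-h)+1,&2h\le i\le h+k.\end{cases}$$

The "if" direction is [So, Theorem 1.1]. The "only if" direction is new. It gives, for example, the sharp replacement for Guzman's conjecture discussed in [So]: if $\operatorname{rk}H=\operatorname{rk}K=m\ge2$ and $\operatorname{rk}(H\cap K)\ge m$, then $\operatorname{rk}\langle H,K\rangle\le 2m-\lceil2\sqrt{m-1}\,\rceil$.

For non-negative integers $h,k,r$ with $r\le h+k$, define
$$\mu(h,k,r)=\max\{pq:\ p,q\in\mathbb Z,\ 0\le p\le h,\ 0\le q\le k,\ p+q\le h+k+1-r\}.$$
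This function is non-decreasing in $h$ and $k$, and $\mu(h,k,r)\le hk$.

A hyperbolic group is *locally quasiconvex* if all its finitely generated subgroups are quasiconvex. Let $\mathcal Q$ be the class of torsion-free, locally quasiconvex hyperbolic groups that are virtually compact special. By Agol's theorem [Ag], the last condition holds whenever the group acts properly and cocompactly on a CAT(0) cube complex.

**Theorem B.** *Let $G$ be a group in $\mathcal Q$ or a limit group, and let $H,K\le G$ be finitely generated. Let $S\subset G$ be a finite set containing $1$, whose elements lie in distinct $(H,K)$-double cosets and satisfy $H\cap sKs^{-1}\ne1$. Put $J=\langle H,K,S\rangle$. Then $b(J)\le b(H)+b(K)$ and*
$$\sum_{s\in S}b(H\cap sKs^{-1})\le\mu\big(b(H),b(K),b(J)\big).$$
*In particular, (1) holds for all finitely generated $H,K\le G$.*

For the last sentence, suppose that some intersection in (1) is nontrivial. Conjugate $K$ so that $H\cap K\neq1$, and apply the inequality to every admissible $S$.

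**Corollary 1.** *If the sum in Theorem B equals $b(H)b(K)>0$, then $b(J)\le1$. If $G$ is free, then $J$ has rank two. Thus Ivanov's question has a positive answer.*

Indeed, $pq=hk>0$ forces $p=h$ and $q=k$. A remark after Theorem 4.1 in the arXiv version of [I2] asserts, citing [I1], that equality in (1) can occur with $J$ of arbitrarily large rank. That remark is incompatible with Corollary 1, whose free case is proved from first principles in Sections 2–3.

**Corollary 2.** *Inequality (1) and Theorem B hold in every finitely generated one-relator group whose two-generator subgroups are all free.*

These are the one-relator groups with negative immersions [LW]. They lie in $\mathcal Q$ by work of Linton; see [Li, Theorem 1.4 and §1.2].

The proof of Theorem B uses the following result. The $L^2$-Hall property, introduced in [AJ], is recalled in Section 5.

**Theorem C.** *Every group in $\mathcal Q$ is $L^2$-Hall.*

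Fisher and Morales [FM] conjectured the $L^2$-Hall property and (1) for torsion-free groups that have a finite abelian hierarchy and are hyperbolic relative to virtually abelian subgroups. The hyperbolic groups of this kind lie in $\mathcal Q$ by [Wi] and [BW], so Theorems B and C prove that conjecture for hyperbolic groups.

Neither torsion-freeness nor local quasiconvexity can be omitted. Inequality (1) fails for $H=K=\mathbb Z/2*\mathbb Z/3$, and for $H=F_n\rtimes\mathbb Z$, $K=F_n$ with $n\ge2$.

### Method

Section 2 proves an inequality for vector spaces of Malcev–Neumann series by counting orbits of leading terms. The counting is a linear form of Mineyev's essential edges [Mi]. The new point is that the orbits form a bipartite graph, and that the join bounds its number of components from below. Section 3 deduces Theorem A. Sections 4 and 5 prove Theorem C.

Section 6 removes the need for an ordering of $G$ by a reduction to the group $\mathbb Z^2$. There, the passage to finite-index subgroups follows [Ja, AJ, FM]. The use of auxiliary variables permuted by $G$ was suggested by the twisted coefficients in those papers.

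Vector spaces over division rings are left vector spaces throughout.

## 2. An inequality for spaces of series

Let $\Gamma$ be a bi-ordered group and $\Delta$ a division ring. Let $D=\Delta((\Gamma))$ be the ring of series $\sum c_g g$ with well-ordered support, in which $\Delta$ commutes with $\Gamma$. It is a division ring by the Malcev–Neumann theorem [Ne]. For $P\le\Gamma$, put $D_P=\Delta((P))\subset D$.

Write $x|_Y$ for the restriction of a series to $Y\subset\Gamma$. The series supported on $Pg$ are exactly the elements of $D_Pg$. For $d\in D_P$ we have
$$(dx)|_{Pg}=d\,(x|_{Pg}),\qquad (xd)|_{gP}=(x|_{gP})\,d.\tag{2}$$

View a vector in $D^n$ as a function on $\Omega=\Gamma\times\{1,\dots,n\}$. Order $\Omega$ lexicographically, comparing the $\Gamma$-coordinates first. The left action of $\Gamma$ on $\Omega$ is free and preserves the order. For $0\ne x\in D^n$, define:

- the *leading position* $\lambda(x)\in\Omega$, the least element of the support of $x$;
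- $\nu(x)\in\Gamma$, the first coordinate of $\lambda(x)$;
- the *initial vector* $\operatorname{in}(x)\in\Delta^n$, the vector of coefficients of $\nu(x)$.

Call $x$ *monic* if its coefficient at $\lambda(x)$ is $1$. If $d\in D$ has least term $cg$, then
$$\lambda(dx)=g\lambda(x),\qquad \operatorname{in}(dx)=c\operatorname{in}(x).\tag{3}$$
For $A\subset D^n$, put $\lambda(A)=\{\lambda(x):0\ne x\in A\}$.

**Lemma 2.1.**

(a) *Vectors whose initial vectors are $\Delta$-independent are $D$-independent.*

(b) *Vectors whose leading positions lie in distinct $P$-orbits are $D_P$-independent.*

(c) *If $A\subset D^n$ is a $D_P$-subspace, then $\lambda(A)$ is $P$-invariant, and $|P\backslash\lambda(A)|=\dim_{D_P}A$ whenever either side is finite.*

*Proof.* (a) In a nontrivial linear combination, consider the nonzero summands with least $\nu$. By (3), their initial vectors cannot cancel.

(b) By (3), the nonzero summands of a $D_P$-linear combination have distinct leading positions.

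(c) Invariance follows from (3), and the inequality $\le$ follows from (b). Suppose that $\lambda(A)$ consists of the orbits $Pg_j\times\{m_j\}$ for $1\le j\le \ell$. By (2), restriction to these orbits is a $D_P$-linear map $A\to\bigoplus_jD_Pg_j\cong D_P^{\,\ell}$. It is injective, because it retains the leading position of every nonzero vector. ∎

**Proposition 2.2.** *Let $H,K\le\Gamma$. Let $A\subset D^n$ be a $D_H$-subspace of finite dimension $h$, and $B\subset D^n$ a $D_K$-subspace of finite dimension $k$. Put $r=\dim_D(DA+DB)$. Let $S\subset\Gamma$ represent distinct $(H,K)$-double cosets, and put $L_s=H\cap sKs^{-1}$. Then*
$$\sum_{s\in S}\dim_{D_{L_s}}(A\cap sB)\le\mu(h,k,r).$$

*Proof.* **The graph.** Define a bipartite graph $\mathcal G$ with vertex classes $H\backslash\lambda(A)$ and $K\backslash\lambda(B)$. These have sizes $h$ and $k$. For each $s\in S$ and each orbit $L_s\omega\subset\lambda(A\cap sB)$, draw an edge from $H\omega$ to $Ks^{-1}\omega$.

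There are no multiple edges. Indeed, suppose that $(s,\omega)$ and $(s',\omega')$ give the same endpoints. Then $\omega'=u\omega$ and $s'^{-1}\omega'=u's^{-1}\omega$ for some $u\in H$ and $u'\in K$. As the action is free, $us=s'u'$. Hence $s=s'$ and $u\in L_s$, so the two edges coincide.

Thus $\mathcal G$ is finite. By Lemma 2.1(c), its number of edges is the sum to be bounded.

**The graph has at least $r$ components.** Each vertex $v$ is an orbit in $\Omega$, so it has a *label* $m(v)\in\{1,\dots,n\}$, the second coordinate of its points. Adjacent vertices have the same label, which we also assign to the edge joining them.

For each vertex $v$, choose a monic vector $a_v$, in $A$ or $B$ as appropriate, with $\lambda(a_v)\in v$. By Lemma 2.1, these vectors form bases of $A$ and $B$. Put $\bar a_v=\nu(a_v)^{-1}a_v$, so that $\lambda(\bar a_v)=(1,m(v))$. The $D$-linear map
$$\Phi:D^{h+k}\to D^n,\qquad e_v\mapsto\bar a_v,$$
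has image $DA+DB$. So $\dim\ker\Phi=h+k-r$.

Consider an edge from $v$ to $w$. It is defined by a monic $x\in A\cap sB$, say with $\lambda(x)=(g,m)$. Expanding $x$ in the basis of $A$ gives
$$x=\sum_{v'\in H\backslash\lambda(A)}\xi_{v'}\bar a_{v'},\qquad \xi_{v'}\in D_H\,\nu(a_{v'}).$$
A nonzero summand has leading position $(\nu(\xi_{v'}),m(v'))$, which lies in the orbit $v'$. These positions are distinct, so the least of them is $(g,m)$, and it occurs for $v'=v$. Hence $\xi_v$ has least term $g$. Every other nonzero $\xi_{v'}$ satisfies either $\nu(\xi_{v'})>g$, or $\nu(\xi_{v'})=g$ and $m(v')>m$.

Expanding $s^{-1}x$ in the basis of $B$ and multiplying by $s$ gives $x=\sum_{w'}\xi_{w'}\bar a_{w'}$, with the same properties for $w$ in place of $v$. Therefore
$$z=\sum_{v'}\xi_{v'}e_{v'}-\sum_{w'}\xi_{w'}e_{w'}\in\ker\Phi,$$
and
$$\operatorname{in}(z)=e_v-e_w+(\text{a combination of basis vectors with labels}>m).$$

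Take one such $z$ for each edge of a spanning forest of $\mathcal G$. Their initial vectors are $\Delta$-independent. Otherwise, take a nontrivial relation, let $m$ be the least label of an edge occurring in it, and project to the coordinates of label $m$. This gives a nontrivial relation among the vectors $e_v-e_w$ of a forest, which is impossible.

By Lemma 2.1(a), the spanning forest has at most $h+k-r$ edges. So $\mathcal G$ has at least $r$ components.

**Counting.** We may assume that $\mathcal G$ has an edge. Let the components containing edges have $p_j$ and $q_j$ vertices in the two classes. We have shown that $\sum_j(p_j+q_j-1)\le h+k-r$. Put
$$p=1+\sum_j(p_j-1),\qquad q=\sum_jq_j.$$
Then $p\le h$, $q\le k$ and $p+q\le h+k+1-r$. Since $p_j\le p$ for all $j$, the number of edges is at most $\sum_j p_jq_j\le pq\le\mu(h,k,r)$. ∎

## 3. Homology and free groups

Let $G$ be a group and $D\supset\mathbb QG$ a division ring. Suppose that each subgroup $P$ is assigned a division subring $D_P\supset\mathbb QP$, with
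$$D_G=D,\qquad D_P\subset D_{P'}\ \text{ for }P\le P',\qquad gD_Pg^{-1}=D_{gPg^{-1}}.$$
Our first example is $D_P=\mathbb Q((P))$ for bi-ordered $G$.

Homology is taken with coefficients in right modules. Thus $H_1(P;D)=\ker(D\otimes_{\mathbb QP}I_P\to D)$, where $I_P$ is the augmentation ideal. Put
$$V_P=H_1(P;D_P),\qquad U_P=\operatorname{im}(V_P\to V_G).$$
Both are $D_P$-spaces. Extension of scalars between division rings is exact, so $H_1(P;D)=D\otimes_{D_P}V_P$. The image of this space in $V_G$ is $DU_P$.

If $P\ne1$, then $H_0(P;D_P)=0$, because $g-1$ is invertible for $g\neq 1$. Hence $\dim V_P=\max(\operatorname{rk}P-1,0)$ for every finitely generated free $P$.

Conjugation by $g$ on the group and on the coefficients gives a semilinear bijection $c_g:V_P\to V_{gPg^{-1}}$. On $V_G$, it is left multiplication by $g$. This is because conjugation on $G$, paired with $d\mapsto dg^{-1}$, induces the identity on homology [Br, III.8]. Consequently $U_{sKs^{-1}}=sU_K$, and
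$$U_{H\cap sKs^{-1}}\subset U_H\cap sU_K.\tag{4}$$

**Lemma 3.1.** *Suppose that $G=\langle H,K,S\rangle$, that $1\in S$, and that $H\cap sKs^{-1}\ne1$ for all $s\in S$. Then $DU_H+DU_K=V_G$.*

*Proof.* Put $W=DU_H+DU_K$ and $M=D\otimes_{\mathbb QG}I_G$. Let $\partial:M\to D$ be multiplication, so that $V_G=\ker\partial$. Choose $1\ne w\in H\cap K$, and put $z=(w-1)^{-1}\otimes(w-1)$. Then $\partial z=1$. Define $\varepsilon:G\to M/W$ by
$$\varepsilon(g)=1\otimes(g-1)-(g-1)z+W.$$
It satisfies $\varepsilon(gg')=\varepsilon(g)+g\varepsilon(g')$.

For $g\in H$, the displayed representative is the image of a cycle in $D\otimes_{\mathbb QH}I_H$. So $\varepsilon$ vanishes on $H$, and likewise on $K$. For $s\in S$, choose $1\ne u\in H$ and $u'\in K$ with $us=su'$. Then $u\varepsilon(s)=\varepsilon(s)$, so $\varepsilon(s)=0$.

Thus $\varepsilon=0$, and $M=W+Dz$. Since $W\subset\ker\partial$ and $\partial z=1$, we get $W=\ker\partial$. ∎

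**Lemma 3.2.** *Let $F$ be a bi-ordered free group with basis $X$, and let $D_P=\mathbb Q((P))$. Then*
$$V_F=\Big\{(d_x)\in\bigoplus_{x\in X}D_F:\ \sum_x d_x(x-1)=0\Big\}.$$
*For every $P\le F$, the map $V_P\to V_F$ is injective. Its image consists of the elements of $V_F$ whose coordinates are supported in finitely many right cosets of $P$.*

*Proof.* The left module $I_F$ is free on the elements $x-1$. So $H_1(F;M)=\ker(\bigoplus_XM\to M)$ for every right module $M$. By Shapiro's lemma, $V_P=H_1(F;M)$ for $M=D_P\otimes_{\mathbb QP}\mathbb QF$. This $M$ is the submodule $\bigoplus_{Pg}D_Pg$ of $D_F$. ∎

**Proof of Theorem B for free groups.** Replace $G$ by the finitely generated free group $J$. Choose a bi-order on it, and use $D_P=\mathbb Q((P))$. Then $V_G\cong D^{b(J)}$.

By Lemma 3.2, $\dim_{D_P}U_P=b(P)$ for every finitely generated $P$. This includes $H$, $K$ and, by Howson's theorem, each $H\cap sKs^{-1}$. By Lemma 3.1, $DU_H+DU_K=V_G$, which gives $b(J)\le b(H)+b(K)$. Now apply Proposition 2.2 to $A=U_H$ and $B=U_K$, and use (4). ∎

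**Proof of Theorem A.** By [So, Theorem 1.1], only necessity remains. The join has rank between $2$ and $h+k+2$, so $0\le i\le h+k$. If $c=0$ there is nothing more to prove.

Otherwise, apply the free case of Theorem B with $S=\{1\}$ and $b(J)=h+k+1-i$. It gives $i\ge1$ and
$$c-1\le\max\{pq:\ 0\le p\le h,\ 0\le q\le k,\ p+q\le i\}.$$
This maximum is $\lfloor i^2/4\rfloor$ if $i\le2h$, and $h(i-h)$ if $2h\le i\le h+k$. ∎

## 4. Free-by-cyclic groups

The key property of free groups used above was the injectivity of $V_P\to V_G$. We now extend it.

A subgroup $C\le G$ has *finite height* if there is an $n$ such that $\bigcap_{j=1}^n g_jCg_j^{-1}$ is finite whenever the cosets $g_1C,\dots,g_nC$ are distinct.

**Proposition 4.1.** *Let $G=F\rtimes\langle t\rangle$ be bi-ordered, with $F$ free of any rank and $\langle t\rangle\cong\mathbb Z$. Let $D_P=\mathbb Q((P))$. If every finitely generated subgroup of $F$ has finite height in $G$, then $V_H\to V_G$ is injective for every $H\le G$.*

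*Proof.* For $P\le F$, regard $V_P$ as a subspace of $V_F$, by Lemma 3.2.

**Step 1: a description of $V_P$.** Let $P\le G$ not be contained in $F$. Write $P=P_0\rtimes\langle u\rangle$ with $P_0=P\cap F$, and put
$$R_P=\bigoplus_{j\in\mathbb Z}D_{P_0}u^j\subset D_P.$$
This is a skew Laurent polynomial ring over a division ring. Such a ring is a left and right principal ideal domain, so its torsion-free modules are flat.

Make $V_{P_0}$ a left $R_P$-module by letting $u$ act as $c_u$. Every $g\in P$ then acts as $c_g$. We claim that the natural map gives an isomorphism
$$D_P\otimes_{R_P}V_{P_0}\cong V_P.\tag{5}$$
Both sides vanish if $P_0=1$. Otherwise $H_0(P_0;D_P)=0$. The Wang sequence then identifies $V_P$ with the coinvariants of $u$ on $H_1(P_0;D_P)=D_P\otimes_{D_{P_0}}V_{P_0}$. Here $u$ acts by $d\otimes v\mapsto du^{-1}\otimes c_u(v)$, and (5) follows.

**Step 2: $V_F$ is flat over $R_G$.** Let $E$ be the union of the rings $D_C$ over all finitely generated $C\le F$. It is a division ring normalized by $t$, and it is closed under restriction of series. Put
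$$R=\bigoplus_jEt^j,\qquad V=H_1(F;E)\subset V_F.$$
Then $V$ is an $R$-module, and $V_F=D_F\otimes_EV=R_G\otimes_RV$. So it suffices to show that $V$ is torsion-free over $R$.

Suppose not. A nonzero torsion element generates a nonzero $R$-submodule $W$ of finite dimension over $E$. Choose an $E$-basis $v_1,\dots,v_m$ of $W$. Choose a finitely generated $C\le F$ such that all coordinates of all $v_j$ lie in $D_C$.

Say that $P\le F$ *carries* if $W\cap V_P\ne0$. By Lemma 3.2, $C$ carries. The trivial group does not carry, as its first homology is zero. Since $W$ is invariant under every $c_g$, carrying is invariant under conjugation in $G$.

*Claim. If $P$ carries, then $P\cap fCf^{-1}$ carries for some $f\in F$.*

Take $0\ne v=\sum e_jv_j\in W\cap V_P$, with $e_j\in E$. Choose $f$ such that the coordinatewise restriction $v'=v|_{fC}$ is nonzero. By (2),
$$v'=\sum_j(e_j|_{fC})\,v_j\in W.$$
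The coordinates of $v'$ are supported in finitely many sets $Pg\cap fC$. Each of these is empty or a right coset of $P\cap fCf^{-1}$. So $v'\in V_{P\cap fCf^{-1}}$ by Lemma 3.2, and the claim follows.

Apply the claim to $t^{-j}Pt^j$ and conjugate back. This shows that if $P$ carries, then so does $P\cap g_jCg_j^{-1}$ for some $g_j\in t^jF$. By induction, there are $g_j\in t^jF$ such that
$$C\cap g_1Cg_1^{-1}\cap\dots\cap g_nCg_n^{-1}$$
carries for every $n$. These groups are nontrivial, hence infinite. The cosets $g_jC$ are distinct, because they lie in distinct cosets of $F$. This contradicts the finite height of $C$.

**Step 3: injectivity.** By (5) and flatness, the map $V_F\to D_G\otimes_{R_G}V_F=V_G$ is injective. This settles the case $H\le F$.

Otherwise, write $H=H_0\rtimes\langle u\rangle$ with $H_0=H\cap F$, $u\in t^eF$ and $e\ge1$. By (5), the map $V_H\to V_G$ is the composite
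$$D_H\otimes_{R_H}V_{H_0}\longrightarrow D_H\otimes_{R_H}V_F=(D_H\otimes_{R_H}R_G)\otimes_{R_G}V_F\longrightarrow D_G\otimes_{R_G}V_F.$$
The first arrow is injective, because $D_H$ is torsion-free and hence flat over $R_H$. By Step 2, the second arrow is injective provided that the multiplication map $D_H\otimes_{R_H}R_G\to D_G$ is injective.

To check this, take a $D_{H_0}$-basis $(w_\ell)$ of $\bigoplus_{0\le j<e}D_Ft^j$. It generates $R_G$ as a left $R_H$-module. Suppose that $\sum d_\ell w_\ell=0$ is a finite relation with $d_\ell\in D_H$. For each $n\in\mathbb Z$, restricting it to $\bigcup_{0\le j<e}u^nFt^j$ gives
$$\sum_\ell(d_\ell|_{u^nH_0})\,w_\ell=0.$$
The coefficients lie in $u^nD_{H_0}$, so they vanish. Hence every $d_\ell$ is zero. ∎

## 5. The $L^2$-Hall property

From here on we use the following known results.

**(F1)** Let $G$ be torsion-free and virtually compact special. Then $G$ satisfies the strong Atiyah conjecture [Sc]. So the division closure $\mathcal D_G$ of $\mathbb QG$ in its algebra of affiliated operators is a division ring. For $P\le G$, the ring $\mathcal D_P$ is the division subring generated by $\mathbb QP$, and $b(P)=\dim H_1(P;\mathcal D_P)$. If $P$ has finite index, then $\mathcal D_G=\bigoplus_{Pg}\mathcal D_Pg$. See [Lü, Chapter 10].

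**(F2)** If $G$ is also bi-ordered, then $\mathcal D_G$ embeds in $\mathbb Q((G))$ over $\mathbb QG$. This is the uniqueness of Hughes-free division rings [Hu]; see [JL].

**(F3)** The class $\mathcal Q$ and the class of limit groups are closed under taking finitely generated subgroups. Their members are torsion-free and virtually compact special [HW, Wi]. For finitely generated subgroups $P,P'$ of such a group, $P\cap P'$ is finitely generated (by quasiconvexity, or by [Da]). Also, $PP'$ is closed in the profinite topology ([HW, M1] for $\mathcal Q$, and [MM] for limit groups).

**(F4)** Quasiconvex subgroups of hyperbolic groups have finite height [GMRS].

**(F5)** Every group in $\mathcal Q$ is virtually free-by-cyclic, with free kernel of possibly infinite rank [FLS, Theorem A.2]. For the groups of Corollary 2 this was proved in [KL]. Every group in $\mathcal Q$ is also virtually bi-orderable, since it virtually embeds in a right-angled Artin group [HW, DT].

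Let $G$ be as in (F1). For $P\le M\le G$, say that $P$ is *$L^2$-independent in $M$* if $H_1(P;\mathcal D_M)\to H_1(M;\mathcal D_M)$ is injective. By extension of scalars, $\mathcal D_M$ may be replaced here by any division ring containing it. In particular, $P$ is then $L^2$-independent in every group between $P$ and $M$.

The group $G$ is *$L^2$-Hall* if every finitely generated subgroup is $L^2$-independent in some finite-index subgroup.

**(F6)** Limit groups are $L^2$-Hall [BK], [FM, Theorem B].

**Proof of Theorem C.** Let $1\ne G\in\mathcal Q$, and let $H\le G$ be finitely generated.

First suppose that $G=F\rtimes\mathbb Z$ is bi-ordered with $F$ free, and use $D_P=\mathbb Q((P))$. By (F4) and Proposition 4.1, the finite-dimensional space $V_H$ embeds in $V_G\cong D^n$. By Lemma 2.1, it has a finite basis whose leading positions lie in distinct $H$-orbits.

Only finitely many elements of $G$ carry one of these positions to a different one, and none of these elements lies in $H$. By (F3), some finite-index subgroup $M\ge H$ contains none of them. The positions then lie in distinct $M$-orbits, so the basis is $D_M$-independent by Lemma 2.1(b). Hence the composite
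$$H_1(H;D_M)=D_M\otimes_{D_H}V_H\longrightarrow H_1(M;D_M)\longrightarrow V_G$$
is injective. By (F2), $H$ is $L^2$-independent in $M$.

In general, (F5) gives a finite-index normal subgroup $G'\le G$ of the kind just treated. So $H'=H\cap G'$ is $L^2$-independent in a finite-index subgroup of $G'$. Let $N$ be the normal core in $G$ of that subgroup. Then $H'$ is $L^2$-independent in $M'=H'N$.

Put $M=HN$. We have $M=M'H$ and $M'\cap H=H'$. By (F1), $\mathcal D_M$ is therefore induced from $\mathcal D_{M'}$ both along $M'\le M$ and, as an $H$-module, along $H'\le H$. Shapiro's lemma identifies $H_1(H;\mathcal D_M)\to H_1(M;\mathcal D_M)$ with the injective map $H_1(H';\mathcal D_{M'})\to H_1(M';\mathcal D_{M'})$. So $H$ is $L^2$-independent in $M$. ∎

## 6. Proof of Theorem B

The groups in Theorem B are not assumed to be orderable. For subgroups of finite index, the next result replaces Proposition 2.2.

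**Proposition 6.1.** *Let $G$ be torsion-free and virtually compact special, and let $H,K\le G$ have finite index. Let $A\subset\mathcal D_G^{\,n}$ be a $\mathcal D_H$-subspace of dimension $h$, and $B\subset\mathcal D_G^{\,n}$ a $\mathcal D_K$-subspace of dimension $k$. Put $r=\dim_{\mathcal D_G}(\mathcal D_GA+\mathcal D_GB)$. Let $S\subset G$ represent distinct $(H,K)$-double cosets, and put $L_s=H\cap sKs^{-1}$. Then*
$$\sum_{s\in S}\dim_{\mathcal D_{L_s}}(A\cap sB)\le\mu(h,k,r).$$

*Proof.* **Auxiliary variables.** Let $Z$ be the free abelian group, written multiplicatively, on the finite $G$-set $G/H\sqcup G/K$. Put $\tilde G=Z\rtimes G$. Let $N$ be the kernel of the action of $G$ on $Z$.

The group $\tilde G$ is torsion-free. It contains $Z\times N$ with finite index, so it is virtually compact special. By (F1), $\Delta=\mathcal D_{\tilde G}$ is a division ring containing $\mathcal D_G$.

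Let $\theta\in Z$ be the generator corresponding to the coset $H\in G/H$. Let $\eta_g\in Z$ be the generator corresponding to $gK\in G/K$. Then $\theta$ commutes with $\mathcal D_H$, the element $\eta_1$ commutes with $\mathcal D_K$, and $g\eta_sg^{-1}=\eta_{gs}$.

**Reduction to $\mathbb Z^2$.** Order $\Gamma=\langle x,y\rangle\cong\mathbb Z^2$ lexicographically with $x,y>1$, and put $D=\Delta((\Gamma))$. Define
$$\alpha=(1-\theta x)^{-1}\in D_{\langle x\rangle},\qquad\beta_s=(1-\eta_sy)^{-1}=s\beta_1s^{-1}\in D_{\langle y\rangle}.$$
These elements commute. In $D^n$, let $\hat A$ be the $D_{\langle y\rangle}$-span of $\alpha A$, and let $\hat B$ be the $D_{\langle x\rangle}$-span of $\beta_1B$.

Since $\alpha$ commutes with $\mathcal D_H$, we have $\dim\hat A\le h$. Likewise $\dim\hat B\le k$. The space $D\hat A+D\hat B=DA+DB$ has dimension $r$ over $D$. Proposition 2.2, applied to the subgroups $\langle y\rangle$ and $\langle x\rangle$ of $\Gamma$, gives
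$$\dim_\Delta(\hat A\cap\hat B)\le\mu(h,k,r).$$

For $v\in A\cap sB$ we have
$$\alpha\beta_sv=\beta_s(\alpha v)=(\alpha s)(\beta_1s^{-1}v)\in\hat A\cap\hat B.$$
Choose a $\mathcal D_{L_s}$-basis of $A\cap sB$ for each $s\in S$. List all these vectors as $v_\ell$, where $v_\ell$ belongs to the basis for $s_\ell$. It remains to show that the vectors $\alpha\beta_{s_\ell}v_\ell$ are $\Delta$-independent.

**Independence.** Comparing coefficients of $x^iy^j$, a linear relation among these vectors is a tuple $(\delta_\ell)$ in $\Delta$ such that
$$\sum_\ell\delta_\ell\,\theta^i\eta_{s_\ell}^{\,j}\,v_\ell=0\qquad\text{for all }i,j\ge0.\tag{6}$$
Suppose that there is a nonzero relation. Choose one with minimal support. After reindexing and scaling, assume that $\delta_1=1$, and put $s=s_1$.

The tuples $(\theta\delta_\ell-\delta_\ell\theta)$ and $(\eta_s\delta_\ell-\delta_\ell\eta_{s_\ell})$ also satisfy (6), and they have smaller support. So they vanish:
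$$\theta\delta_\ell=\delta_\ell\theta,\qquad\eta_s\delta_\ell=\delta_\ell\eta_{s_\ell}.\tag{7}$$

Fix $\ell$ with $\delta_\ell\neq0$. By (F1), we can write uniquely $\delta_\ell=\sum_ge_g\,g$, where $g$ runs over a transversal of $N$ in $G$ and $e_g\in\mathcal D_{Z\times N}$. The coefficients $e_g$ commute with $Z$. Comparing coefficients in (7) shows that $e_g\ne0$ implies
$$g\theta g^{-1}=\theta\quad\text{and}\quad\eta_{gs_\ell}=\eta_s.$$
That is, $g\in H$ and $gs_\ell K=sK$. Hence $s_\ell=s$ and $g\in L_s$.

So the relation involves only basis vectors of $A\cap sB$. Since $N\le L_s$, its coefficients lie in $\mathcal D_{Z\rtimes L_s}$. Taking $i=j=0$ in (6) gives $\sum\delta_\ell v_\ell=0$.

By (F1), a right transversal of $L_s$ in $G$ is a basis both of $\mathcal D_G$ over $\mathcal D_{L_s}$ and of $\Delta$ over $\mathcal D_{Z\rtimes L_s}$. Therefore
$$\Delta^n=\mathcal D_{Z\rtimes L_s}\otimes_{\mathcal D_{L_s}}\mathcal D_G^{\,n}.$$
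So the basis of $A\cap sB$ remains independent over $\mathcal D_{Z\rtimes L_s}$. This is a contradiction. ∎

**Proof of Theorem B.** By (F3), we may replace $G$ by $J$. Use the notation of Section 3 with $D_P=\mathcal D_P$. Then $V_G\cong\mathcal D_G^{\,b(J)}$, and $\dim U_P\le b(P)$ for finitely generated $P$. Lemma 3.1 gives $\mathcal D_GU_H+\mathcal D_GU_K=V_G$. In particular, $b(J)\le b(H)+b(K)$.

Put $K_s=sKs^{-1}$ and $L_s=H\cap K_s$. Each $L_s$ is finitely generated by (F3). By Theorem C or (F6), it is $L^2$-independent in a finite-index subgroup $M_s\le G$.

We claim that some finite-index normal subgroup $N\le G$ has the following properties:

1. the double cosets $(HN)s(KN)$, for $s\in S$, are distinct;
2. $HN\cap K_sN\le M_s$ for all $s\in S$.

Both properties pass to smaller $N$, so they can be arranged separately. The first can be arranged because each $HsK=HK_s\,s$ is closed in the profinite topology.

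For the second we argue as in [M2]. Fix $s$, and put $H_s=H\cap M_s$. Let $u_1,\dots,u_m$ represent the right cosets of $H_s$ in $H$ other than $H_s$ itself. Since $H\cap K_s\le H_s$, no $u_j$ lies in $H_sK_s$. This set is closed, so we can choose $N\le M_s$ such that no $u_j$ lies in $H_sK_sN$. Then $H\cap K_sN\le H_s$, and hence $HN\cap K_sN=(H\cap K_sN)N\le M_s$. This proves the claim.

Now put
$$A=\mathcal D_{HN}U_H,\qquad B=\mathcal D_{KN}U_K,\qquad \bar L_s=HN\cap K_sN.$$
Then $\dim A\le b(H)$, $\dim B\le b(K)$ and $\mathcal D_GA+\mathcal D_GB=V_G$. By (4), $A\cap sB$ contains $\mathcal D_{\bar L_s}U_{L_s}$, which is the image of
$$H_1(L_s;\mathcal D_{\bar L_s})\longrightarrow H_1(\bar L_s;\mathcal D_{\bar L_s})\longrightarrow H_1(G;\mathcal D_G).$$
The first map is injective, because $L_s\le\bar L_s\le M_s$. The second is bijective, by (F1) and Shapiro's lemma. Hence $\dim_{\mathcal D_{\bar L_s}}(A\cap sB)\ge b(L_s)$.

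Proposition 6.1, applied to $HN$ and $KN$, now gives
$$\sum_{s\in S}b(L_s)\le\mu\big(\dim A,\dim B,b(J)\big)\le\mu\big(b(H),b(K),b(J)\big).\qquad∎$$
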